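\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}

\title{On the approximability of covering polygons by rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rectangle cover number $\theta(P)$ of an orthogonal polygon $P$ is the least number of axis-parallel rectangles whose union is $P$. A long-standing problem asks whether $\theta(P)$ can be approximated within a constant factor in polynomial time. We show that it cannot, unless $\mathrm{P}=\mathrm{NP}$, even when $P$ is a rectangle with unit square holes. The strongest previous lower bound was APX-hardness. We also show that the natural linear program has unbounded integrality gap. Following an idea of Bonamy, Csik\'os, Gujgiczer and Yuditsky for dominating sets, we work with an annotated problem, in which some rectangles are free and some points count as covered. We prove that the annotated problem is hard, and then remove the annotation inductively at a small amortized cost.
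\end{abstract}

\section{Introduction}

Covering a region by few rectangles is one of the oldest geometric covering problems. It appears in \cite[Problem SR25]{GJ79} as \emph{rectilinear picture compression}.

\paragraph{Polygons and covers.} A \emph{polygon} $P$ is a finite connected union of squares of the integer grid, possibly with holes. A \emph{cover} of $P$ is a family of axis-parallel rectangles whose union is $P$. The rectangles may overlap, and we may assume that they are unions of grid squares. We write $\theta(P)$ for the least size of a cover.

\paragraph{Covering as domination.} Join each square of $P$ to the rectangles $R\subseteq P$ that contain it. A cover is then a set of rectangles dominating all squares, and $\theta(P)$ is the value of the integer program
\begin{equation}\label{eq:ip}
\text{minimize }\sum_{R\subseteq P}x_R\quad\text{subject to}\quad\sum_{R\supseteq s}x_R\ge1\ \text{ for each square $s$ of $P$},\qquad x_R\in\{0,1\}.
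\end{equation}
Let $\theta^*(P)$ be the value of its linear relaxation. Heinrich-Litan and L\"ubbecke \cite{HL06} describe the following as the main open problem of the area.

\begin{question}\label{q}
Is there a constant $C$ such that $\theta(P)$ can be approximated within a factor $C$ in polynomial time?
\end{question}

\subsection{Previous work}

\subsubsection{Polygons without holes}
Chaiken, Kleitman, Saks and Shearer \cite{CKSS81} proved a min-max theorem for polygons that are convex in both directions. Gy\H{o}ri \cite{G84} extended it to vertically convex polygons, for which Franzblau and Kleitman \cite{FK84} gave an exact polynomial algorithm. Franzblau \cite{F89} gave a $2$-approximation for all polygons without holes. Basu Roy \cite{BR24} studied local search on these polygons.

\subsubsection{Polygons with holes}
In general, Franzblau's algorithm has ratio $O(\log\theta)$. Anil Kumar and Ramesh \cite{KR03} obtained the ratio $O(\sqrt{\log n})$, where $n$ is the complexity of the polygon. In the experiments of \cite{HL06} the relaxation of \eqref{eq:ip} was very tight, and it was proposed there as a route to a constant ratio.

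\subsubsection{Negative results}
Masek showed that computing $\theta$ is NP-hard (see \cite{GJ79}), and Culberson and Reckhow \cite{CR94} showed this for polygons without holes. Berman and DasGupta \cite{BD97} proved that the problem with holes is APX-hard. This excludes ratios below some fixed constant, and it is the strongest lower bound listed in \cite{BR24}.

\subsection{Our results}

We answer Question~\ref{q} in the negative, assuming $\mathrm P\ne\mathrm{NP}$.

\begin{theorem}\label{thm:main}
For every constant $C$, it is NP-hard to approximate $\theta(P)$ within a factor $C$. This holds even if $P$ is given as a $0/1$ matrix and is obtained from a rectangle by deleting pairwise disjoint interior unit squares.
\end{theorem}

The same construction gives an unconditional result for the linear program.

\begin{theorem}\label{thm:lp}
For every constant $C$, there is a polygon $P$ with $\theta(P)\ge C\cdot\theta^*(P)$.
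\end{theorem}

\subsection*{Organization}
Section~\ref{sec:annot} defines the annotated problem and the operations used throughout. Section~\ref{sec:remove} turns annotated instances into polygons. Section~\ref{sec:bundle} builds the main gadget, and Section~\ref{sec:red} proves Theorems~\ref{thm:main} and~\ref{thm:lp}. We conclude in Section~\ref{sec:ccl}.

\section{An annotated covering problem}\label{sec:annot}

Bonamy, Csik\'os, Gujgiczer and Yuditsky \cite{BCGY25} strengthen statements about domination by two sets: a set $X$ of vertices that dominate at no cost, and a set $Y$ of vertices that need not be dominated. They carry these sets through an induction, in one case paying for $X$ with an additive term. They also note that annotated instances can behave much worse than plain ones. Their $3$-degenerate example is such an instance, together with one vertex that dominates all of $Y$.

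We use the same two annotations. A single rectangle cannot take care of them here, so we arrange many copies of an annotated instance and let few rectangles serve all the copies.

\begin{definition}[Picture]
A \emph{picture} $\Pi$ consists of finitely many objects in a square:
\begin{itemize}
\item points, called \emph{targets} and \emph{holes};
\item pairwise disjoint horizontal segments, called \emph{rows};
\item open axis-parallel rectangles that contain no hole, each of which is a \emph{choice}, a \emph{paid rectangle} or a \emph{bar}.
\end{itemize}
The paid rectangles and the bars must cover each row apart from finitely many points, called its \emph{joints}, and every target must be a joint.
\end{definition}

The bars form the free set $X$, and the points on no row form the set $Y$. The \emph{box} of a set of points is the smallest closed axis-parallel rectangle containing it. Let $\tau(\Pi)$ be the least number of hole-free boxes that cover the targets, and let $\sigma(\Pi)$ be the least number of choices that do so.

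A \emph{wall} is a hole on a row. A \emph{joint line} is a vertical line through a joint or along a side of a bar. A point is \emph{exposed} if it lies in the closure of no rectangle of the picture. Only the order of the coordinates matters. To place an object \emph{next to} another means to place it closer than any other coordinate already in use.

\begin{definition}[Walled picture]
A picture is \emph{walled} if the following hold. Every target has walls directly above it, directly below it, and on both sides in its row. If a joint line contains a target or a wall, then all joints on it are targets or walls. Every hole other than a wall is exposed and lies on no joint line.
\end{definition}

Suppose that each bar has a \emph{level} in $\{1,\dots,H\}$. Let $V_1\supseteq\dots\supseteq V_H$ be finite sets of vertical lines that contain no hole, joint or side of a rectangle. The lines of $V_h$ cut the square into the \emph{slabs} of level $h$. A \emph{strip} of level $h$ is the horizontal strip spanned by a bar of that level. A \emph{cell} is the intersection of a strip and a slab of the same level, including its top edge. It is a \emph{left cell} if it contains the top left corner of a bar of its level, and then its bottom right corner is called \emph{open}. \emph{Right cells} and their open corners are defined symmetrically.

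\begin{definition}[Graded picture]
The picture is \emph{graded} if the following hold.
\begin{enumerate}[(G1)]
\item Each bar of level $h$ crosses a line of $V_h$. No rectangle contains a point where a line of $V_h$ meets the boundary of a strip of level $h$. Strips that differ, or have different levels, share no boundary line.
\item Each cell contains at most one vertical side of a bar of its level. Cells in the same slab contain the same kind of side: left, right or none.
\item The points of a bar close to its top corners lie in no other rectangle.
\item For each left cell, either no second bar has its top left corner in the cell, or for each target in the cell, the box of that target and the open corner contains a hole. The symmetric statement holds for right cells.
\end{enumerate}
\end{definition}

By (G1), two strips are either disjoint or nested, with the later level inside. For a graded picture, let $p(\Pi)$ be the total number of paid rectangles, rows and joint lines, and let $f(\Pi)$ be the total number of bars, holes and cells.

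\begin{theorem}\label{thm:remove}
There is an absolute constant $c$ with the following property. For fixed $H$ and $m$, given a walled and graded picture $\Pi$ with at most $H$ levels, one can compute in polynomial time a polygon $P$ as in Theorem~\ref{thm:main} and an integer $N\ge1$ such that
\[
\frac{\tau(\Pi)}{3}\ \le\ \frac{\theta(P)}{N}\ \le\ \sigma(\Pi)+c\Big(p(\Pi)+\frac{f(\Pi)}{m}\Big).
\]
The upper bound also holds for the fractional versions of $\theta$ and $\sigma$.
\end{theorem}

\paragraph{Proof technique.} The proof of Theorem~\ref{thm:main} has three steps.
\begin{itemize}
\item We prove Theorem~\ref{thm:remove} by merging the bars of $m$ copies, one level at a time. The gaps left by the merging are covered by rectangles that are reused over many rounds.
\item We build a gadget with $q$ groups of targets, in which covering all groups costs no more than covering one.
\item We connect copies of the gadget so that covering a small part of a group is useless, and encode Label Cover.
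\end{itemize}
The products below are of the digit-reversal type used, for instance, by Pach and Tardos \cite{PT13}. The reuse of objects over rounds resembles the construction of Hart and Sharir \cite{HS86}. The encoding of labels by subsets goes back to Lund and Yannakakis \cite{LY94}.

\subsection{Products of pictures}

Let $A$ and $B$ be pictures, called the \emph{guest} and the \emph{host}. Select some horizontal lines of $A$ and some vertical lines of $B$, called \emph{sockets}. Sockets must avoid the holes, and must not be grading lines or strip boundaries. Widen each socket of $B$ into a narrow \emph{shaft} of full height that holds a copy of $A$. Widen each socket of $A$ into a thin \emph{floor} of full width that holds a copy of $B$. All guests use the same heights, and all hosts the same abscissas. A rectangle that crosses a socket is stretched, and one that ends on a socket stays outside it. The result is the \emph{product}.

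No rectangle contains a hole of another copy. Every point outside all shafts and floors is exposed.

\begin{lemma}\label{lem:prod}
If $A$ and $B$ are graded, then so is their product, with the levels of $A$ followed by those of $B$.
\end{lemma}

\begin{proof}
To each level of the guests, add all lines of the host and a line next to each side of each shaft, outside it. Strip boundaries of guests avoid the floors, and the added lines avoid the shafts. This gives (G1). The lines next to the shafts give (G2). Corners of guest bars lie outside the floors, and the points of a host bar near its corners lie outside the shafts. This gives (G3). A cell of a host lies in a floor. A left cell of a guest sticks out of its shaft only to the left, where no host bar begins, and symmetrically for right cells. Hence (G4) is inherited.
\end{proof}

\paragraph{Products along marks.} A \emph{mark} is an exposed point whose coordinates are used by no other object. We perturb marks after each operation to keep this true. In a product \emph{along marks}, the sockets are the lines through given marks of $A$ and $B$. Each crossing of a shaft with a floor then belongs to one mark of a guest and one mark of a host. We replace these two by a single new mark, with the abscissa of the former and the height of the latter. Each given mark of each copy is used exactly once.

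The \emph{power} $A^m$ is the product along marks of the guest $A^{m-1}$ and the host $A$. At each of its marks $m$ copies of $A$ meet, each lying in a shaft of the next wider one.

A rectangle \emph{follows} a mark if it lies next to the mark, either below it, or to its right, or with its top left corner below and to the right of it. A crossing of a shaft with a floor contains no hole, target, corner of a bar, or point mentioned in (G1). Hence a rectangle that followed one of the two old marks can be extended harmlessly so that it follows the new one. An \emph{anchor} is a paid rectangle that follows a mark from below.

\subsection{Layers}

A \emph{layer} is a graded picture whose rows have full width, together with some vertical lines called \emph{columns}. Its targets must be exactly the joints on columns. Its holes must be exposed and lie on no row, column or joint line.

In the \emph{product of layers}, the sockets are all rows of the guest and all columns of the host. The rows of the product are those of the hosts, and its columns are those of the guests. A crossing of a row with a column corresponds to one such crossing in a guest and one in a host. It is a target if both of these are. We add a hole in each region outside the shafts and floors.

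The product is a layer. Indeed, a row of a host is covered across a shaft by a rectangle of the host, unless it has a target there, and in that case it is covered as the row of the guest was. Condition (G4) persists, since every new target comes from an old one. Because of the added holes,
\begin{equation}\label{eq:local}
\text{\emph{every hole-free box of targets lies in one shaft or in one floor.}}
\end{equation}
Such a box therefore projects to a hole-free box of targets in a single copy.

\paragraph{Wiring layers.} Consider a $0/1$ matrix whose columns are split into $k$ intervals, such that each row has at most one $1$ in each interval. We represent it by a layer with a target for each $1$. Draw a grading line near each end of each interval. In each row, cover each interval by two thin bars, each crossing one of these lines. The two bars meet at the target, or on a fixed line that is not a column if there is no target. The $i$-th bar of each row has level $i$, the bars get thinner as $i$ grows, and $V_i$ consists of the lines from the $i$-th onwards. Finally, put four holes around each target, just above and below the bars and just left and right of the column.

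The result is a layer with $2k$ levels, in which every hole-free box of targets lies in one row or one column. Its strips, its grading lines and its pattern in (G2) do not depend on the entries of the matrix. Hence different copies of a wiring layer in a product may use different matrices.

\begin{lemma}\label{lem:row}
Let a horizontal strip meet no object of a graded picture. Then we can add a row in this strip, with prescribed joints off the grading lines, so that the picture stays graded. Each gap between consecutive joints needs one new bar and one new level.
\end{lemma}

\begin{proof}
Add an initial level without bars that has a line in every gap. Cover each gap by a thin bar. If $h$ is the last level with a line in the gap, give this bar its own level between $h$ and $h+1$. The lines of this level are those of $V_h$, except for the lines in gaps whose bars come earlier. Make the new bars thinner as their levels grow. An earlier bar of the row then crosses no line of a later level, and each later bar crosses a line in its own gap. Conditions (G1)--(G4) follow.
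\end{proof}

\section{Removing the annotation}\label{sec:remove}

In this section we prove Theorem~\ref{thm:remove}. We build pictures that consist of stretched, and possibly mirrored, copies of $\Pi$, together with further paid rectangles and holes. Some paid rectangles are anchors, and the mark of each anchor is declared \emph{left} or \emph{right}.

Let $F$ consist of targets, at most one left mark and at most one right mark. Call $F$ \emph{clear} if its box has no hole, its left mark is above and to the left of all its targets, and its right mark is above and to the right of them. The \emph{weight} of $F$ is the number of its marks plus the number of copies of $\Pi$ in which it has a target. We maintain the following property.
\begin{enumerate}
\item[($\star$)] Every clear set has weight at most $3$.
\end{enumerate}
Products along marks of one kind preserve ($\star$). Indeed, because of the walls, a clear set with a target of a guest stays in the shaft of that guest, and a clear set with a target of a host stays in the floor of that host. Within that copy, each new mark is at the place of an old mark of the same kind.

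We start with a picture that consists of one left and one right anchor, and perform $2m$ rounds. A round takes a picture $S$ without bars, with equally many left and right anchors, and returns another such picture. It has two steps.

\subsection{Anchoring the bars}

Consider the bars of $\Pi$ whose left sides lie on a given joint line. By (G3) their strips are disjoint. Split them into \emph{groups} of $m$ consecutive bars, of which the last may be smaller. Do the same for right sides. The number $g$ of groups is at most $2f(\Pi)/m+2p(\Pi)$.

For each group of left sides, take a socket next to its joint line, on the right, and use as guest the power $S^m$ along left marks. For groups of right sides, use the mirror image of this arrangement. Form the product with host $\Pi$, using the heights of the marks of $S^m$ as sockets. We call the host copies \emph{new}.

Consider a new copy and a group $R_1,\dots,R_k$ of left sides in it, listed from top to bottom. At the corresponding mark of $S^m$ there are anchors $W_1,\dots,W_m$, listed from the narrowest copy to the widest. Give $W_i$ its own mark again, close to the old one and, if $i>1$, to the right of the shaft holding the narrower copies. For $i\le k$, put this mark just below the top of $R_i$, and shorten $R_i$ so that it begins just to the right of the mark. Put the remaining marks below the new copy, at decreasing heights. Raise each $W_i$ to follow its mark. Finally, add one paid rectangle that extends from the joint line into $W_1$, stopping before the mark of $W_1$, and from the top of $R_1$ to the bottom of $R_k$.

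This rectangle and $W_i$ cover what the rows have lost from $R_i$. The marks are exposed, by (G3) and because wider anchors end lower. Property ($\star$) persists as in a product along marks. Every top corner of a bar is now \emph{anchored}: it lies next to a mark of the corresponding kind, whose anchor overlaps the bar and extends below it. A strip contains targets of only one copy, and its only marks are those next to corners of bars of that copy. All new copies have the same grading lines, and (G1) and (G2) still hold.

\subsection{Merging the bars}

We treat the levels $h=1,\dots,H$ in order, skipping those without bars. Let $A$ be the current picture, with $a$ strips of level $h$. Put $B_1=A$. Given $B_t$, with $b$ strips of level $h$, we construct $B_{t+1}$ from $b$ copies of $A$, again called guests, and $a$ copies of $B_t$, called hosts.

Cut each guest along the lines of $V_h$ and along the boundaries of its strips of level $h$. Call the resulting rectangular parts \emph{tiles}. Vertically, a guest consists of $a$ strips and $a+1$ other parts.
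\begin{itemize}
\item \emph{Abscissas.} All hosts use the same abscissas. In each slab of the host, insert a narrow copy of the same slab of guest $j$, for every $j$. If the slab contains a side of a level-$h$ bar in the $j$-th strip of the host, insert it at that side. Otherwise insert it next to a line of $V_h$ that bounds the slab.
\item \emph{Heights.} From top to bottom, place the first non-strip parts of all guests one after another, then host $1$, then the second non-strip parts, then host $2$, and so on. Insert the $i$-th strip of guest $j$ into host $i$, directly above its $j$-th strip.
\end{itemize}
Stretch all rectangles and rows accordingly.

By (G1), a rectangle of a guest that crosses a horizontal cut crosses no vertical cut. It therefore uses only abscissas of that guest or only heights of that guest, and contains no hole, target or mark of another. The tiles inside a host are inserted at points that lie in none of its rectangles. So the same is true for the rectangles of a host.

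By (G2), each level-$h$ bar of a guest now lies directly above a corresponding bar of a host. Replace the two by one bar, whose horizontal extent is that of the guest's bar and whose vertical extent spans both. The parts of rows that the host's bar loses are covered by the host's anchors. The top corners of the merged bar are anchored by the marks of the guest. All lines of $V_h$ are still common to all new copies, and (G1) and (G2) hold for level $h$ and all later levels.

Now add a hole just outside each corner of each tile, with two exceptions. We skip tiles that lie inside a bar, and we skip the open corners of left and right cells. All other corners are exposed. This completes $B_{t+1}$.

\begin{claim}
The picture $B_{t+1}$ satisfies \textup{($\star$)}.
\end{claim}

\begin{proof}
Let $F$ be clear, with box $Q$. We may assume that $F$ has targets in at least two copies of $\Pi$.

Suppose that a tile contains a point of $F$. If $Q$ stays within the horizontal or the vertical extent of the tile, then $F$ lies in one guest, and we apply ($\star$) there. Otherwise $Q$ passes over a corner of the tile. Because of the added holes, only an open corner is possible. So the tile is a left cell containing the top left corner of $Q$, or a right cell containing its top right corner.

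We may therefore assume that the points of $F$ in guests lie in at most two such cells. These cells lie in the same strip, so their targets belong to one copy. Hence $F$ contains a target of a host. By the walls of this target, $F$ meets no other host.

Suppose that there is a left cell as above. The host's target is to the right of it, so $F$ has no right mark in the cell. If $F$ has a left mark, then this mark lies in the cell. Moreover, $F$ cannot have both a left mark and a target in the cell. Indeed, in the first case of (G4), the only left mark in the cell is next to the corner of its own bar, so it is to the right of all targets in the cell. In the second case, $F$ has no target in the cell, because $Q$ contains the open corner.

Thus the cell contributes exactly $1$ to the weight. Replace the points of $F$ in it by the host's mark next to which the cell was inserted. Do the same for a right cell. We obtain a clear set of the host with the same weight, and apply ($\star$) there.
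\end{proof}

In $B_m$, each bar of level $h$ has replaced $m$ original bars. Declare these bars paid, and continue with $B_m$ and the next level. After level $H$ no bars remain, and the round ends.

\subsection{The polygon}

We count objects per copy of $\Pi$. Suppose that $S$ has $\ell$ left anchors. The anchoring step creates $\ell^m$ new copies and uses $gm\ell^{m-1}$ copies of $S$, which have $2gm\ell^m$ anchors. So each round adds one copy of $\Pi$ for every $2gm$ anchors. Merging does not change these proportions. After $2m$ rounds there are $g$ anchors per copy.

Each copy also accounts for its own paid rectangles, for $g$ rectangles added at joint lines, and for at most $f(\Pi)/m$ merged bars. While it is new, a copy is a guest at most once per level. Hence there are $O(f(\Pi))$ holes per copy.

Now regard all holes other than walls as marks, take the $m$-th power along them, and turn the resulting marks back into holes. This leaves $O(f(\Pi)/m)$ such holes per copy. By the walls, a hole-free box with a target projects to a hole-free box in a single factor of the power. By ($\star$), it has targets in at most three copies of $\Pi$. Let $N$ be the final number of copies.

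Give one line of unit squares to each coordinate in use, and one to each interval between or beyond the coordinates. Delete the squares of the holes, and let $P$ be the resulting polygon. A cover of $P$ has at least $\tau(\Pi)$ rectangles that meet the targets of any given copy. Hence $\theta(P)\ge N\tau(\Pi)/3$.

For the upper bound, take $\sigma(\Pi)$ choices in each copy, and all paid rectangles. The points of rows that remain uncovered lie on hole-free joint lines, and each such line needs one rectangle. The horizontal lines through rows need at most two further rectangles per row. The line through a hole that is not a wall needs two. Each region between consecutive lines of these two kinds needs one. In total this is $N\sigma(\Pi)+O\big(N(p(\Pi)+f(\Pi)/m)\big)$ rectangles. The choices may equally be taken fractionally.

The number of operations depends only on $H$ and $m$, and each increases the size polynomially. This proves Theorem~\ref{thm:remove}. \qed

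\section{Covering many groups at once}\label{sec:bundle}

\begin{lemma}\label{lem:bundle}
For all positive integers $q,k,z$ there are an integer $M\ge1$ and a layer $L$ with the following properties.
\begin{enumerate}[(a)]
\item There are $qM$ \emph{main} rows, $qM$ main columns, $kqM$ \emph{extra} rows and $kqM$ extra columns. Every crossing that involves an extra row or column is a target, called extra. The other targets, called main, match the main rows with the main columns.
\item The main targets are split into $q$ \emph{groups} of size $M$. No hole-free box contains two targets of the same group.
\item There are $M$ choices, which cover all main targets, and at most $M/z$ paid rectangles.
\item A hole-free box of targets that contains an extra target lies in one row or one column.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=4(q+1)z$. We start with a single choice and no target. In stage $i=1,\dots,q$, every choice receives a target of group $i$ at its top left corner. A stage has two phases. The first supplies paid rectangles below and to the right of the future targets, and the second creates the targets. After stage $q$ we perform the first phase once more.

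\paragraph{Conventions.} After each product we perturb targets and marks so that they have distinct coordinates. Rows and sides of rectangles move with them. The box of two targets in different factors contains a point outside all shafts and floors, and we put a hole there. So (b) persists for the groups that are already complete.

Some products below add one bar at each crossing of a shaft with a floor. This bar has the full height of the floor. It has an \emph{inner} side in the shaft and an \emph{outer} side just beyond the line next to the shaft. These bars form a new level between those of the guest and those of the host. Its lines are the lines of the host, the lines next to the shafts, and a line just beyond each outer side. The last lines are also added to the levels of the guest.

\paragraph{First phase.} Let $G$ be the current picture. Put a mark next to the top left corner of each choice, above it and to its left.

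We build pictures $S$ whose marks all have anchors. Each anchor has a \emph{wing}: a paid rectangle that spans the height of the mark, begins to the right of the mark and within the horizontal extent of the anchor, and ends to the right of all other objects and grading lines. Wings may share their right ends. The points just left of the top left corner of each anchor are exposed. Initially $S$ is one anchor with a wing. We perform the following round $m$ times.

Take the product along marks of the guest $S$ and the host $G$. At each new mark, let the anchor of the guest and the choice of the host follow it. If the choice had a target at its corner, add a bar from the right end of the wing to the abscissa of this target. Prolong the row of the target to the left side of the anchor. The new part of the row is covered by the bar, the wing and the anchor.

Now take the $m$-th power. At each of its marks, $m$ anchors and $m$ choices meet. Replace the mark by $m+1$ nearby points that increase in both coordinates. For $j\le m$, the $j$-th point lies in the $j$-th widest copy, to the left of the narrower copies, and becomes the mark of the anchor of that copy. The last point is called a \emph{site}, and the $m$ choices follow it. Add one thin paid rectangle that follows the site from the right, spans the heights of the $m+1$ points, and extends to the right beyond everything else. It is the new wing of all $m$ anchors. The result is the next $S$. Sites are not used as marks in this phase.

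At the end we discard the marks of the anchors and call the picture $G'$. Each of its choices follows a site, and each site is followed by $m$ choices and a wing.

\paragraph{Second phase.} Start afresh with a picture $S$ that consists of one anchor, and perform the following round $m$ times.

Let $B=G'$, with the sites as marks. Replace $B$ by the product along marks of the guest $S$ and the host $B$, and do the following at each new mark.
\begin{itemize}
\item Split the mark into two points that increase in both coordinates. The first becomes the mark of the guest's anchor, which follows it. The second is the new site, and the wing follows it.
\item Put a target of group $i$ just left of the shaft and slightly below the top of the anchor. Make it the top left corner of one of the choices that followed the old site. The other choices follow the new site.
\item Add a bar from the abscissa of the target to just left of the anchor's mark. Add a row from the target to the right end of the wing. It is covered by the bar, the anchor and the wing.
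\end{itemize}
Carry out $m$ such products, always using only the sites of $B$ as its marks. Then every choice has its target. Discard the sites. The result, with the marks of its anchors, is the next $S$.

At the end of the phase, the points just left of each new target are exposed. Put one hole next to each new target on its upper left, and one on its lower left. The box of two new targets contains a hole next to the one further right. This proves (b) for group $i$.

\paragraph{Counting.} In both phases, each round adds as many choices as there are anchors, and multiplies all existing objects by the same factor. So a phase uses one anchor for every $m$ choices. The first phase also uses one initial wing per anchor and one new wing per $m$ choices. If $M$ is the final number of choices, there are at most $4(q+1)M/m=M/z$ paid rectangles. After the last first phase, every target lies inside its choice. This proves (c).

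\paragraph{Completing the layer.} The main columns are the vertical lines through the targets. Add the extra columns on the right. Each row now runs from the left side of an anchor to the right end of a wing, and the points just beyond its ends are exposed. Extend it to full width by thin bars, with joints at the extra columns. Grade these bars from left to right as in a wiring layer, after all other levels. Their lines lie in the margins and between the extra columns. Add the extra rows by Lemma~\ref{lem:row}, and put four holes around each extra target. This gives (a) and (d).

\paragraph{The grading.} By Lemma~\ref{lem:prod}, it remains to check the objects added after products. A new level has the floors as its strips, and its lines avoid the shafts. A new wing is thin and meets no strip boundary. This gives (G1) and (G2). The inner top corner of a new bar is at the right end of a wing or next to the place of a guest's mark. Its outer top corner is outside the shaft and above the host. This gives (G3).

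For (G4), first consider left cells. Each contains only one top left corner when its level is created. Apart from those in the margins, top left corners created later are of two kinds. Some lie at the top of a floor, beyond the line next to a shaft, and hence in no left cell of a guest or a host. The others lie at the right end of a wing. When the wing is created, this end is to the right of all lines, and products never bring it into a left cell of an existing level. So the first case of (G4) always holds.

Next consider right cells. The outer cell of a bar from a first phase lies between a shaft and the line just beyond a target, and no corner is ever added to it. The inner cell of a bar from a second phase is a crossing of a shaft with a floor. Each target placed there later has a hole on its lower left inside this cell, so the second case of (G4) holds.
\end{proof}

\section{The reduction}\label{sec:red}

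An instance of \emph{Label Cover} with $t$ labels is a bipartite graph with sides $U$ and $U'$, together with a map $\pi_{uv}:[t]\to[t]$ for each edge $uv$, where $u\in U$. A labeling satisfies the edge $uv$ if $\pi_{uv}$ sends the label of $v$ to the label of $u$.

\begin{theorem}[\cite{ALMSS98,R98}; see \cite{F98} for bounded degrees]\label{thm:lc}
For every $\delta>0$ there is $t$ such that the following problem is NP-hard. Given an instance with $t$ labels whose graph is regular of positive degree at most $t$, distinguish the case where some labeling satisfies all edges from the case where every labeling satisfies less than a $\delta$ fraction of them.
\end{theorem}

The theorem is usually stated for biregular graphs. Duplicating vertices makes the graph regular without changing the optimum. Put $n=|U|=|U'|$.

\subsection{The construction}

A \emph{type} is a set $T\subseteq[t]$. A \emph{state} is a pair $(T,i)$ with $0\le i\le|T|$. It is \emph{initial} if $i=0$ and \emph{final} if $i=|T|$. If $a$ is the $i$-th smallest element of $T$, then the \emph{$a$-step} of $T$ leads from $(T,i-1)$ to $(T,i)$. Let $\nu$ be the number of states, and put
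\[
\lambda=\frac1{120\nu},\qquad \mu=\frac{\lambda}{20\cdot2^t}.
\]
Partition a cyclic group $\ZZ_z$ into one residue for each label and one nonempty set $Z_s$ for each state $s$. We require that every nontrivial character has average at most $\lambda$ in absolute value on each $Z_s$. For large $z$, a random partition has this property by the Chernoff bound. Let $K$ be large in terms of $t$, and let $q$ be a multiple of $2^t$ that is much larger than $K$.

Take $L$ from Lemma~\ref{lem:bundle} with $k=1/\lambda$. It has $d=(k+1)qM$ rows and $d$ columns. Assign $q/2^t$ of its groups to each type. Each residue $\rho\in\ZZ_z$ gives states to rows and columns of $L$ as follows.
\begin{itemize}
\item If $\rho\in Z_s$, then all rows and columns get the state $s$.
\item If $\rho$ is the residue of a label $a$, consider each main target whose type $T$ contains $a$. Its row gets the state before the $a$-step of $T$, and its column gets the state after it. The other rows and columns get no state.
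\end{itemize}

Let $\Pi_0$ be the product of the layers
\[
J_0,\ L_1,\ J_1,\ \dots,\ J_{K-1},\ L_K,\ J_*,\ L'_K,\ J'_{K-1},\ \dots,\ J'_1,\ L'_1,\ J'_0,
\]
where each layer is the host for the product of those after it. Every $L_j$ and $L'_j$ equals $L$, and the others are wiring layers. A copy of a layer is addressed by a column of each earlier layer and a row of each later layer. A target of $\Pi_0$ selects a row and a column in every layer, and these cross at a target in each of the addressed copies.

The layer $J_0$ has one row, and its columns are indexed by $\ZZ_z$. For $0<j<K$, the rows and columns of $J_j$ are indexed by $\ZZ_z$. The rows of $J_*$ are indexed by $U\times\ZZ_z$, and its columns by $U'\times\ZZ_z$. Write $y_j,x_j$ for the row and column selected in $J_j$, write $(u,y_K)$ for the row selected in $J_*$, and write $\eta_j,\xi_j$ for the row and column selected in $L_j$. A copy of $L_j$ has the residue $x_{j-1}+y_j$, which gives states to its rows and columns.

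An entry of $J_0$ is $1$ if $\eta_1$ has an initial state. An entry of $J_j$ is $1$ if $\xi_j$ and $\eta_{j+1}$ have the same state. These conditions depend only on the entry and the address of its copy. The primed layers are defined in the same way, with rows and columns exchanged. An entry of $J_*$ with vertices $u$ and $v$ is $1$ if the following holds: $uv$ is an edge, the column of $L_K$ has the final state of a type $T$, and the row of $L'_K$ has the final state of $[t]\setminus\pi_{uv}^{-1}(T)$.

To make $J_*$ a wiring layer, color $U'$ with at most $t^2$ colors so that vertices with a common neighbor get different colors. Use one interval of columns for each color and residue.

Put $\alpha_j=(x_{j-1},\xi_j)$ and $\beta_j=(y_j,\eta_j)$. There are $r=(zd)^K$ sequences $\alpha=(\alpha_1,\dots,\alpha_K)$. Let $\alpha'$ be the corresponding sequence of rows of the primed layers. A \emph{left network} consists of the copies of $J_0,\dots,L_K$ with given $u$ and $\alpha'$. Symmetrically, a \emph{right network} is given by $v$ and $\alpha$. There are $2nr$ networks. In each, every residue occurs in $Kr/d$ copies of $L$. Put
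\[
\omega=\frac{KrM}{d}\le\frac{Kr}{q},\qquad \sigma_0=2nr\omega .
\]
By Lemma~\ref{lem:bundle}(c), $\Pi_0$ has at most $\sigma_0$ paid rectangles.

\begin{lemma}\label{lem:yes}
If some labeling satisfies all edges, then $\sigma(\Pi_0)\le\sigma_0$.
\end{lemma}

\begin{proof}
In each network, take all choices in those copies of $L$ whose residue belongs to the label of the network's vertex. Consider a target of $\Pi_0$, with edge $uv$. Its states in the left network lead from the initial to the final state of a type $T$. Hence for each $a\in T$ it uses a main target in a copy with the residue of $a$. The same holds on the right for $[t]\setminus\pi_{uv}^{-1}(T)$. The label of $u$ lies in the first of these sets, or the label of $v$ lies in the second.
\end{proof}

\subsection{Covers of one network}

By \eqref{eq:local}, each hole-free box of targets of $\Pi_0$ projects to a hole-free box of targets in one copy of one layer. We assign it to that copy, and to the network containing the copy. A box in a copy of $J_*$ lies in one row or one column. We assign it to the left network of that row or to the right network of that column.

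Fix a left network. Its \emph{hubs} of rank $j<K$ are its copies of $J_j$. Its hubs of rank $K$ are the copies of $J_*$ with the given $\alpha'$, restricted to the rows of the given $u$. A hub of rank $j$ is addressed by $(\alpha_1,\dots,\alpha_j,\beta_{j+1},\dots,\beta_K)$, so there are $r$ hubs of each rank. In a copy of $L_j$, each row comes from a hub of rank $j-1$, and each column leads to a hub of rank $j$.

A hub is \emph{spoiled} if a box is assigned to it, or if an assigned box lies in a single row or column of $L$ that is incident with it. If a box could spoil two hubs, we let it spoil only one. By Lemma~\ref{lem:bundle}(d), no assigned box contains an extra target between two unspoiled hubs.

No state is \emph{alive} at a spoiled hub. At an unspoiled hub of rank $0$, the initial states are alive. At an unspoiled hub of rank $j>0$, the state $s$ is alive if some target of a copy of $L_j$ has these three properties:
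\begin{itemize}
\item it lies in no assigned box;
\item its column has state $s$ and leads to this hub;
\item the state of its row is alive at the hub that the row comes from.
\end{itemize}

\begin{lemma}\label{lem:list}
Let $C\ge1$. Suppose that $K$ is large in terms of $t$, that $q$ is large in terms of $C$, $K$ and $t$, and that at most $C\omega$ boxes are assigned to the network. Then at least $3/4$ of the hubs of rank $K$ have a list of at most $20C$ labels with the following property: the final state of every type disjoint from the list is alive at the hub.
\end{lemma}

\begin{proof}
At most $\varepsilon r$ hubs are spoiled, where $\varepsilon=CK/q$. Choose all $\alpha_i$ and $\beta_i$ independently and uniformly. This determines a hub of each rank. For a fixed state $s$, let $f_j$ indicate that $s$ is alive at the hub of rank $j$. We first show that for $j<j'$,
\begin{equation}\label{eq:mix}
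\Pr[f_j=1,\ f_{j'}=0]\le\frac\lambda2\Pr[f_j\ne f_{j'}]+\varepsilon .
\end{equation}

Define a random step from $(y,\eta)$ to $(x,\xi)$ as follows. The sum $x+y$ is uniform in $Z_s$. If $\eta$ is main, then $\xi$ is a uniform extra column. If $\eta$ is extra, then $\xi$ is a uniform main column with probability $\lambda$, and a uniform extra column otherwise. This step is doubly stochastic, uses only extra targets, and has second singular value at most $\lambda$. Its tensor powers have the same bound on the second singular value.

Apply the step from $\beta_i$ to $\alpha_i$ for all $j<i\le j'$. Each hub on the way is uniformly distributed, and $s$ stays alive unless one of them is spoiled. So under this coupling, the event in \eqref{eq:mix} has probability at most $\varepsilon$. Now fix the coordinates shared by the two hubs, and let $a,b$ be the conditional means of $f_j,f_{j'}$. By the singular value bound, the coupled and the independent probabilities of the event differ by at most
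\[
\lambda\sqrt{a(1-a)b(1-b)}\le\frac\lambda2\big(a(1-b)+b(1-a)\big).
\]
Averaging proves \eqref{eq:mix}.

We have $\Pr[f_{j-1}\ne f_j]=\EE f_j-\EE f_{j-1}+2\Pr[f_{j-1}=1,f_j=0]$. From now on let $j$ also be uniform in $[K]$. By \eqref{eq:mix} and telescoping,
\[
\Pr[f_{j-1}\ne f_j]\le 2/K+4\varepsilon .
\]

A \emph{window} consists of $j$ and all coordinates other than $\alpha_j$ and $\beta_j$. It has $zd$ \emph{input} hubs of rank $j-1$ and $zd$ \emph{output} hubs of rank $j$. Call it \emph{calm} if at most a $\mu$ fraction of its outputs are spoiled, and for every state the conditional probability of $f_{j-1}\ne f_j$ is at most $\mu$. By Markov's inequality and the choice of $K$ and $q$, the random window is calm with probability at least $0.98$. In a calm window, each state is of one of two kinds. It is \emph{on} if it is alive at all but a $2\mu$ fraction of the inputs and of the outputs. It is \emph{off} if it is alive at no more than a $2\mu$ fraction of each.

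Call a label \emph{heavy} in a window if at least $zM/2$ boxes are assigned to the $z$ copies of $L_j$ in the window that have the residue of this label. There are $\omega/(zM)$ windows, so the expected number of heavy labels is at most $2C$. With probability at least $0.9$ there are at most $20C$.

Suppose that, in a calm window, the $a$-step of $T$ leads from a state that is on to one that is off. We claim that $a$ is heavy. The copies with the residue of $a$ contain $zqM/2^t$ main targets of type $T$. These match at least a $10\mu$ fraction of the inputs with distinct outputs. For at least half of them, the first state is alive at the input, the output is unspoiled, and the second state is not alive there. Each such target lies in an assigned box. By Lemma~\ref{lem:bundle}(b), a box contains at most $q/2^t$ of them. So there are at least $zM/2$ boxes, as claimed.

Finally, for each state we exclude three events:
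\begin{itemize}
\item the window is calm, and $f_j$ disagrees with the state being on or off;
\item the state is initial and $f_j=0$;
\item $f_j=1$ and $f_K=0$.
\end{itemize}
By \eqref{eq:mix}, their total probability is at most $\nu(2\mu+2\lambda+3\varepsilon)\le0.05$. So with probability more than $3/4$, none of them occurs, and the window is calm with at most $20C$ heavy labels. Then all initial states are on. If $T$ contains no heavy label, then all states of $T$ are on, and so its final state is alive at the hub of rank $K$.
\end{proof}

The properties of $L$ used here are symmetric in rows and columns. So the lemma also holds for right networks.

\begin{lemma}\label{lem:no}
Let $C\ge1$, and choose $K$ and $q$ as in Lemma~\ref{lem:list} for $20C$. If $\tau(\Pi_0)\le C\sigma_0$, then some labeling satisfies at least a $\frac1{3(400C)^2}$ fraction of the edges.
\end{lemma}

\begin{proof}
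At most $nr/10$ networks receive more than $20C\omega$ boxes. Choose $\alpha$, $\alpha'$ and an edge $uv$ uniformly. They determine a left and a right hub of rank $K$. By Lemma~\ref{lem:list}, with probability at least $1-\frac1{10}-\frac14-\frac14>\frac13$ both hubs have lists of size at most $400C$. Fix $\alpha$ and $\alpha'$ for which this holds for at least a third of the edges, and write $A_u$ and $A_v$ for the lists.

Consider such an edge, and let $T=[t]\setminus A_u$. The final state of $T$ is alive at the left hub. If $A_v$ were disjoint from $[t]\setminus\pi_{uv}^{-1}(T)$, then the final state of this type would be alive at the right hub. The two sequences of targets that witness this, joined by their entry of $J_*$, would form an uncovered target of $\Pi_0$. Hence $\pi_{uv}(A_v)\cap A_u\ne\emptyset$. Choosing a uniform label from each list proves the lemma.
\end{proof}

\subsection{Proofs of the main theorems}

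\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Given $C$, apply Theorem~\ref{thm:lc} with $\delta=1/(3(400C)^2)$, and construct $\Pi_0$. All parameters other than $n$ are constants. We turn $\Pi_0$ into a walled picture with few rows and joint lines. Let $D$ be a large constant.

First, consider the product of the primed layers, which has constant size. Before using it as a guest, add one row above it and one below it by Lemma~\ref{lem:row}. Their joints are on its columns, and we declare these joints to be walls. These rows are never used as sockets. They give $2znr\le\sigma_0$ additional rows in $\Pi_0$.

Second, take a wiring layer with one row and $2D+1$ targets. Turn the targets in odd positions into walls. Use this layer as a host for $\Pi_0$, with the remaining $D$ columns as sockets.

Third, stack $D$ copies of the result vertically, with the same abscissas and levels. The resulting picture $\Pi$ is walled and graded, with a constant number of levels. It consists of $D^2$ copies of $\Pi_0$, and the walls separate their targets. Hence $\tau(\Pi)\ge D^2\tau(\Pi_0)$ and $\sigma(\Pi)\le D^2\sigma(\Pi_0)$.

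The picture $\Pi_0$ has $O(n)$ rows and joint lines, with a constant independent of $D$. Each of these, apart from the added rows, is shared by $D$ copies in $\Pi$. Therefore $p(\Pi)\le2D^2\sigma_0+O(Dn)\le3D^2\sigma_0$ for large $D$.

At each level, one of the numbers of strips and of slabs is bounded by a constant and the other is $O(n)$. The same holds for the numbers of floors and shafts in each product. Hence $f(\Pi)=O(n)$, and a constant $m$ gives $f(\Pi)/m\le D^2\sigma_0$.

Apply Theorem~\ref{thm:remove}. If all edges can be satisfied, then Lemma~\ref{lem:yes} gives
\[
\theta(P)\le(4c+1)\,ND^2\sigma_0 .
\]
If every labeling satisfies less than a $\delta$ fraction, then Lemma~\ref{lem:no} gives
\[
\theta(P)\ge\frac C3\,ND^2\sigma_0 .
\]
Since $c$ is absolute and $C$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lp}}]
Take $\delta$ as above. Consider the graph $K_{t,t}$ with independent random bijections $\pi_{uv}$. The probability that some labeling satisfies a $\delta$ fraction of the edges is at most $t^{2t}2^{t^2}t^{-\delta t^2}$, which is less than $1$ for large $t$. For a suitable instance we therefore obtain $\theta(P)\ge CND^2\sigma_0/3$.

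Give weight $1/t$ to every choice in a copy of $L$ whose residue belongs to a label. The total weight in $\Pi_0$ is $\sigma_0$. The two types of any target have sizes that sum to $t$, so this is a fractional cover. By Theorem~\ref{thm:remove}, $\theta^*(P)\le(4c+1)ND^2\sigma_0$.
\end{proof}

\section{Conclusion}\label{sec:ccl}

Unless $\mathrm P=\mathrm{NP}$, covering an orthogonal polygon by rectangles has no constant-factor approximation in polynomial time. By \cite{F89}, holes are necessary for this. The exponent of our reduction grows very quickly with the factor $C$, and we have not tried to control it. This leaves the following question.

\begin{question}
What is the best approximation ratio achievable in polynomial time, as a function of the size of the polygon? Does it have the same order as the largest value of $\theta/\theta^*$?
\end{question}

Theorem~\ref{thm:remove} removes a free set $X$ only when it is graded. It would be interesting to know for which other families of rectangles such a statement holds.

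\end{document}
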